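\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,bm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}{\operatorname}
\newcommand{\SH}{\op{SH}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\Si}{\Sigma^\infty}
\newcommand{\Oi}{\Omega^\infty}
\newcommand{\Lmot}{L_{\op{mot}}}

\begin{document}

\title{Higher Euler classes and a motivic Arone--Mahowald theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
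We describe the obstructions to splitting off a free summand from a vector bundle of rank $r\geq 3$ on a smooth affine variety of arbitrary dimension $d$ in characteristic zero. Suppose that the base field is not formally real. Besides the Euler class in stable cohomotopy, there is then one obstruction for each prime power $p^a$ with $p^ar-2a\leq d$, and it is $p$-primary torsion. This follows from a computation of the layers of the Taylor tower of $\A^r\setminus 0$ in terms of partition complexes, which yields a motivic version of the vanishing theorem of Arone and Mahowald.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When does a vector bundle $\E$ of rank $r$ on a smooth affine variety $X$ of dimension $d$ split off a trivial line bundle? This question is one of the main reasons for studying characteristic classes in Chow--Witt theory. For $r>d$ the bundle always splits, by a theorem of Serre. For $r=d$, Morel \cite{Mo} showed that the Chow--Witt Euler class is the only obstruction, and Hornbostel and Wendt \cite{HW} analysed this class by computing the Chow--Witt ring of ${\op{B}}\op{SL}_r$.

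In general, the Postnikov tower gives $d-r+1$ successive obstructions, with coefficients in the homotopy sheaves $\bm\pi_i(\A^r\setminus 0)$. Asok and Fasel studied the second one, cf.~\cite{AF}. The strongest general result in the literature is the $\mathbb{P}^1$-Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH}, which led to their proof of Murthy's conjecture in characteristic zero. It says that the relevant sheaves are stable as long as $d\leq 2r-3$. The following theorem describes what happens outside that range. We write $S^{\E}$ for the Thom spectrum and $D_m$ for the motivic extended power, formed over the \'etale classifying space of $\Sigma_m$.

\begin{theorem}\label{thm:split}
Let $k$ be a field of characteristic $0$ which is not formally real, let $X$ be a smooth affine $k$-scheme of dimension $d$, and let $\E$ be a vector bundle of rank $r\geq 3$ on $X$. There are spectra $H_n(\E)\in\SH(X)$, compatible with pullback, and classes
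\[
\op{e}_n(\E)\in[\one_X,\Sigma H_n(\E)],\qquad n\geq 1,
\]
where $\op{e}_n$ is defined once nullhomotopies of the previous classes have been chosen. They have the following properties.
\begin{enumerate}[(1)]
\item The bundle $\E$ splits off a free rank one summand if and only if the choices can be made so that all $\op{e}_n(\E)$ vanish.
\item We have $\Sigma H_1(\E)=S^{\E}$, and $\op{e}_1(\E)$ is the stable cohomotopy Euler class. Moreover, $\Sigma H_2(\E)=D_2(\Sigma^{-1}S^{\E})$.
\item For $n\geq 2$, the group containing $\op{e}_n(\E)$ is zero unless $n=p^a$ is a prime power. In that case it is $p$-primary torsion, and it is zero if $d<p^ar-2a$.
\end{enumerate}
\end{theorem}

Thus $\op{e}_2$, $\op{e}_3$, $\op{e}_4$ and $\op{e}_5$ enter in dimensions $2r-2$, $3r-2$, $4r-4$ and $5r-2$, and there is no $\op{e}_6$. A given prime $p$ contributes only about $\log_p(d/r)$ higher classes. Theorem~\ref{thm:general} extends the result to free summands of any rank and to formally real fields.

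The spectra $H_n$ are the layers of a Taylor tower in the sense of Weiss \cite{We}, and our main result is their computation. Let $\partial_j$ be the $j$-th Goodwillie derivative of the identity functor of spaces, i.e., the dual of the partition complex. Let $\Phi_m=\op{colim}_i\Sigma^{-i}D_m\Sigma^i$ be the linearization of $D_m$. In topology it vanishes for $m\geq 2$. Motivically it has to be retained, because a finite \'etale cover need not split locally in the Nisnevich topology.

\begin{theorem}\label{thm:main}
Let $k$ be any field of characteristic $0$, let $r\geq 3$, and put $Y=\Si(\A^r\setminus 0)$. Then $\A^r\setminus 0$ is the limit of a tower of principal fibrations with fibers $\Oi H_n(k^r)$, $n\geq 1$, and the following holds.
\begin{enumerate}[(1)]
\item The spectrum $H_n(k^r)$ has a finite filtration with one quotient
\[
\Sigma^{-b}\,\Phi_{m_1}\cdots\Phi_{m_b}\big((\partial_j\wedge Y^{\wedge j})_{h\Sigma_j}\big)
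\]
for each ordered factorization $n=m_1\cdots m_b\,j$ with $b\geq 0$, $m_i\geq 2$ and $j\geq 1$. Here $(-)_{h\Sigma_j}$ denotes ordinary homotopy orbits.
\item We have $H_n(k^r)=0$ unless $n=p^a$ or $n=2p^a$ for a prime $p$ and some $a\geq 0$. In these cases it is $p$-primary torsion, provided that $n\geq 3$.
\item If $k$ is not formally real and $n\geq 2$, then $H_n(k^r)=0$ unless $n=p^a$. In that case it is $p$-primary torsion and $(p^ar-2a-1)$-connective.
\end{enumerate}
\end{theorem}

The bound in (3) is sharp, cf.~Remark~\ref{rem:sharp}. As a consequence, the stable range of \cite{ABH} is multiplied by about $p/2$ after localization at an odd prime $p$.

\begin{corollary}\label{cor:range}
Let $k$ be a field of characteristic $0$ which is not formally real, and let $r\geq 3$. The map
\[
\bm\pi_i(\A^r\setminus 0)_{(p)}\to\bm\pi_i(\Oi\Si(\A^r\setminus 0))_{(p)}
\]
is an isomorphism for $i<pr-3$ and an epimorphism for $i=pr-3$.
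\end{corollary}

The topological model for Theorem~\ref{thm:main} is the theorem of Arone and Mahowald \cite{AM}, which is also an input to the proof. Its analogue for ${\op{B}}\op{U}(V)$ is due to Arone \cite{Ar2}, and there are equivariant relatives in \cite{ADL,Do}. In topology, the first stage of such an obstruction theory is used in \cite{KW,Hu}.

Complex realization is not conservative and does not see the functors $\Phi_m$, so the motivic statement requires a different argument. We separate the two stabilizations. The passage from spaces to $S^1$-spectra is governed by the classical Goodwillie tower. The passage from $S^1$-spectra to $\mathbb{P}^1$-spectra is linear, and we show that it is governed by the $\Phi_m$. A Sylow argument then disposes of most of these. We do not determine the attaching maps of the filtration in (1), nor the indeterminacies of the classes $\op{e}_n$.

\emph{Structure of the paper:} Section~\ref{sec:prelims} recalls what we need from motivic homotopy theory. Sections~\ref{sec:poly}--\ref{sec:tower} are preparatory: they adapt Weiss's polynomial approximations, filter the suspension spectrum of a principal fibration, and set up the tower. The precise result on the layers is stated in Section~\ref{sec:statement} and proved in Section~\ref{sec:proof}. Section~\ref{sec:euler} contains the application to vector bundles.

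\emph{Conventions:} The base field $k$ has characteristic $0$, and smooth $k$-schemes are quasi-projective. We use the $\infty$-categories $\op{Spc}$, $\op{Spc}_*$, $\SH^{S^1}$ and $\SH$, and the adjunction $\sigma\colon\SH^{S^1}\rightleftarrows\SH\colon\omega$. Undecorated $\Si$ and $\Oi$ refer to $\SH$, and $\T=S^{2,1}$. An object is $a$-connective if its homotopy sheaves vanish in degrees $<a$. A map is $a$-connective if its fibers are.

\section{Recollection on motivic spaces and spectra}\label{sec:prelims}

\subsection{Connectivity and effectivity}

By Morel's work \cite[Chapter 6]{Mo}, \cite{Mo2}, cf.\ also \cite[Section 2]{AWW}, the localization $\Lmot$ over $k$ preserves the connectivity of spaces and spectra. It preserves fiber sequences of Nisnevich sheaves with simply connected base. The functor $\Omega_{\mathbb{G}_m}$ also preserves connectivity. We use three further standard facts.
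\begin{enumerate}[(A)]
\item Let $G\to P\to B$ be a fiber sequence in $\op{Spc}_*(k)$, where $G$ is $a$-connective and $B$ is $b$-connective, $a,b\geq 1$. Then $\Sigma\Si G\to\Si(B/P)$ has $(a+b+1)$-connective cofiber. This is the classical statement, applied to stalks.
\item An $a$-connective map of Nisnevich sheaves induces an $(a-\dim S)$-connective map on sections over a smooth scheme $S$, cf.~\cite[Section 3.7.7]{Lu}.
\item Pullback to the residue fields of $S$ is conservative on $\SH(S)$, cf.~\cite[Appendix B]{BH}.
\end{enumerate}

Let $\V_c\subset\SH(k)$ be generated under colimits and extensions by the spectra $\T^c\wedge\Si_+U$ with $U$ smooth. Its objects are $c$-connective, and
\[
\V_a\wedge\V_b\subset\V_{a+b},\qquad \Sigma^{-1}\V_{c+1}\subset\V_c.
\]
A $q$-effective and $c$-connective spectrum lies in $\Sigma^{c-q}\V_q$, by \cite[Proposition 4]{Ba1}.

Let $O(S^{4,2})$ be the class of weakly $S^{4,2}$-cellular spaces of \cite{ABH}. It is generated under colimits and cofiber extensions by the spaces $\T^2\wedge U_+$. Its objects are simply connected.

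\begin{theorem}[Asok--Bachmann--Hopkins]\label{thm:abh}
\begin{enumerate}[(1)]
\item For $w\geq 2$ and any pointed space $Z$, the map $\T^w\wedge Z\to\Oi\Si(\T^w\wedge Z)$ is $(2w-1)$-connective.
\item The class $O(S^{4,2})$ contains $\Oi H$ for $H\in\V_2$. If it contains the base and the fiber of a fiber sequence, then it contains the total space.
\end{enumerate}
\end{theorem}

Part (1) is obtained by iterating \cite[Theorem 1]{ABH}, and (2) is in Sections 3 and 4 of loc.\,cit. We also need the following form of the conservativity results of \cite{BY,ABH}. Let $\mathcal{O}_i\subset\SH^{S^1}(k)$ be generated under colimits and extensions by the objects $\Sigma^i\mathbb{G}_m^{\wedge 2}\wedge U_+$. Part (2) implies $\omega\V_2\subset\mathcal{O}_2$.

\begin{lemma}\label{lem:detect}
\begin{enumerate}[(1)]
\item If $E\in\mathcal{O}_i$ for some $i$ and $\sigma E$ is $N$-connective, then so is $E$.
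\item Let $f$ be a map in $O(S^{4,2})$. If the cofiber of $\Si f$ is $N$-connective, then $f$ is $(N-1)$-connective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $i<N$. We show that $E\in\mathcal{O}_{i+1}$. The unit $E\to\omega\sigma E$ is $(i+1)$-connective: this holds for generators by Theorem~\ref{thm:abh}(1) with $w=2$, and $\omega$ preserves colimits. Hence $\bm\pi_iE=0$. Choose a cofiber sequence $E''\to E\to E'$ with $E''\in\mathcal{O}_{i+1}$ and $E'$ right orthogonal to $\mathcal{O}_{i+1}$. Then $\Omega^2_{\mathbb{G}_m}E'$ is both $(i+1)$-connective and $i$-truncated, so it vanishes. Since $E'\in\mathcal{O}_i$, we get $E'=0$.

(2) By (1), the cofiber of $f$ in $\SH^{S^1}(k)$ is $N$-connective. The fiber of $f$ is connected with abelian $\bm\pi_1$. Let $\mathbf{A}$, in degree $i$, be its first nonzero homotopy sheaf. By the relative Hurewicz theorem, the cofiber formed in sheaves of spectra has first homotopy sheaf $\mathbf{A}$, in degree $i+1$. As $\mathbf{A}$ is strictly $\A^1$-invariant, it survives $\Lmot$. Hence $i+1\geq N$.
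\end{proof}

\subsection{Extended powers and transfers}\label{sec:powers}

References for the following are \cite[Sections 5 and 16]{BH} and \cite{BEH}. Let $g\colon B_N\to\op{Spec}k$ be the scheme of unordered configurations of $m$ points in $\A^N$. Let $q$ be its tautological cover of degree $m$, with norm functor $q_\otimes$. Then
\begin{equation}\label{eq:Dm}
D_mH=\op{colim}_N\,g_\sharp q_\otimes(q^*g^*H).
\end{equation}
The functor $D_m$ is defined over any base and commutes with base change and sifted colimits. It satisfies the binomial formula $D_m(H\vee H')\simeq\bigvee_iD_iH\wedge D_{m-i}H'$.

Let $\mathcal{P}$, $\mathcal{P}^{\op{fet}}$ and $\mathcal{P}^{\op{fr}}$ denote the presheaves, taking disjoint unions to products, on smooth schemes, on finite \'etale correspondences and on framed correspondences, respectively. There are forgetful functors $\mathcal{P}^{\op{fr}}\to\mathcal{P}^{\op{fet}}\to\mathcal{P}$, which preserve sifted colimits. The free object of $\mathcal{P}^{\op{fet}}$ on $Z\in\mathcal{P}$ is $\mathbb{F}(Z)=\coprod_m\mathbb{F}_m(Z)$. Here $\mathbb{F}_m(Z)$ classifies finite \'etale covers of degree $m$ with a map to $Z$, and $\Si_+\mathbb{F}_m(Z)\simeq D_m\Si_+Z$. So every $N\in\mathcal{P}^{\op{fet}}$ comes with maps
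\[
\mu_m\colon D_m\Si_+N\to\Si_+N.
\]
We write $\odot$ and $\odot^{\op{fr}}$ for the tensoring of $\mathcal{P}^{\op{fet}}$ and $\mathcal{P}^{\op{fr}}$ over pointed presheaves.

Over any base, $\Oi H$ has natural framed transfers \cite{Ho2}. Over $k$, the recognition principle \cite[Section 3.5]{EHKSY} identifies $\V_0$, as a symmetric monoidal category, with the grouplike framed motivic spaces. Under this identification $\Oi$ is the forgetful functor. Moreover, $\Lmot$ of a framed presheaf is computed on the underlying presheaf. It follows that $\Oi$ is conservative and preserves sifted colimits on $\V_0$, and that $\V_0$ is generated under sifted colimits by the $\Si_+U$. Since norms of Thom spectra are Thom spectra, we get $D_m\V_c\subset\V_{mc}$.

\section{Polynomial approximations}\label{sec:poly}

\subsection{Weiss functors}

Let $\mathcal{C}$ be one of $\op{Spc}$, $\op{Spc}_*$, $\SH^{S^1}$, $\SH$. Consider the presheaf of categories which sends a smooth $k$-scheme $S$ to the vector bundles on $S$ of rank at least some fixed $r_0$, with subbundle inclusions as morphisms. A \emph{Weiss functor} is a morphism $F$ from this presheaf to $\mathcal{C}(-)$. We call it \emph{stable} if $\mathcal{C}=\SH$.

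Zariski locally, $F(V)$ is pulled back from $F(k^r)\in\mathcal{C}(k)$. Equivalences can therefore be tested on the \emph{values} $F(k^r)$, and all connectivity statements refer to these. For the same reason, we can apply to Weiss functors any construction which has base change transformations and commutes with smooth base change. This includes colimits, finite limits, $\wedge$, $D_m$, $\Lmot$, and the functors $\Si,\Oi,\sigma,\omega$.

For $\emptyset\neq I\subset\{1,\dots,n+1\}$, let $\op{Fl}_I$ be the variety of flags in $k^{n+1}$ with set of dimensions $I$. Let $U_I$ be the largest tautological subbundle and $u_I\colon S\times\op{Fl}_I\to S$ the projection. Following \cite{We}, put
\[
\tau_nF(V)=\lim_{I}u_{I*}F(V\oplus U_I),\qquad T_nF=\op{colim}(F\to\tau_nF\to\tau_n^2F\to\cdots).
\]
The inclusion $k^n\subset k^{n+1}$ gives maps $T_nF\to T_{n-1}F$. The functor $T_n$ commutes with finite limits, infinite loop functors and the shift $V\mapsto V\oplus k$. On stable functors it also commutes with colimits and with smashing by a constant spectrum, because the $u_I$ are proper. For pointed or spectrum-valued $F$, set $T_{-1}F=*$ and
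\[
L_nF=\op{fib}(T_nF\to T_{n-1}F),\qquad R_nF=\op{fib}(F\to T_{n-1}F).
\]
The next lemma and its proof are modelled on the erratum to \cite{We}.

\begin{lemma}\label{lem:agree}
Let $F\to G$ be a map of Weiss functors. If $F(k^r)\to G(k^r)$ is $((n+1)r-b)$-connective for some constant $b$ and all $r$, then $T_nF\simeq T_nG$.
\end{lemma}

\begin{proof}
By (B), the map $F(V)\to G(V)$ is $((n+1)\op{rk}V-\dim S-b)$-connective on sections over $S$. In the stable case this holds for all $\mathbb{G}_m$-twists. If $u=\max I$, then $\dim\op{Fl}_I\leq u(n+1-u)+\binom{u}{2}$ and $|I|\leq u$. Hence
\[
(n+1)u-\dim\op{Fl}_I-(|I|-1)\geq\tbinom{u}{2}+1\geq 1.
\]
So $\tau_nF\to\tau_nG$ satisfies the estimate on sections with $b-1$ in place of $b$. Now iterate and pass to the colimit.
\end{proof}

\subsection{Monomials}

A \emph{monomial of degree $j$} is a stable Weiss functor
\[
V\mapsto f_\sharp(\Theta\wedge S^{\gamma\otimes V}),
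\]
where $f\colon B\to\op{Spec}k$ is smooth, $\Theta\in\SH(B)$, and $\gamma$ is a vector bundle of rank $j$ on $B$. Let $\M_j$ be the localizing subcategory generated by these.

\begin{lemma}\label{lem:mono}
\begin{enumerate}[(1)]
\item We have $\M_i\wedge\M_j\subset\M_{i+j}$ and $D_m\M_j\subset\M_{mj}$.
\item For $H\in\M_j$, we have $T_nH=0$ if $n<j$, and $H\simeq T_nH$ if $n\geq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first inclusion is clear. Monomials are closed under finite sums and shifts, so they generate $\M_j$ under sifted colimits. By distributivity, the norm of a monomial along a cover of degree $m$ has the form $f'_\sharp(\Theta'\wedge S^{\gamma'\otimes V})$. Here $f'$ is the Weil restriction of $f$ and $\gamma'$ has rank $mj$. Now use \eqref{eq:Dm}.

(2) For the first claim we reduce by colimits to $\Theta$ bounded below and apply Lemma~\ref{lem:agree}.

Let $n\geq j$. The functor $u_{I*}$ commutes with $f_\sharp$ and satisfies the projection formula. It therefore suffices to show that $\one_B\to\lim_Iu_{I*}S^{\gamma\otimes U_I}$ is an equivalence. Let $h\colon Q=\op{Hom}(k^{n+1},\gamma^\vee)\to B$ be the dual of $\gamma\otimes k^{n+1}$. For a subbundle $W\subset\gamma\otimes k^{n+1}$, the scheme $\{(w,\phi)\in W\times Q:\phi(w)=1\}$ is an affine bundle over both $W\setminus 0$ and $Q\setminus W^\perp$. This gives $S^W\simeq Q/(Q\setminus W^\perp)$, functorially in $W$. By localization, our map is thus obtained by applying $h_\sharp$ to
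\[
\one_Q\to\lim_Iz_{I*}\one,
\]
where $z_I$ is the proper map whose fiber over $\phi$ is the variety $\op{Fl}_I(\ker\phi)$.

By (C) and proper base change, we may check the latter map at a point $\phi$. Then $\kappa=\dim\ker\phi\geq 1$. The projection $\op{Fl}_{I\cup\{\kappa\}}(\ker\phi)\to\op{Fl}_I(\ker\phi)$ is an isomorphism for every $I$, including $I=\emptyset$. So the cube is cartesian.
\end{proof}

\section{Suspension spectra of principal fibrations}\label{sec:filt}

We need a version of the Snaith-type filtration of $\Si\Oi H$, cf.~\cite{Ar1} for the topological case.

\begin{proposition}\label{prop:filt}
Let $H\in\V_c$ with $c\geq 1$, and let $P$ be the fiber of a map $B\to\Oi\Sigma H$ in $\op{Spc}(k)$. There is a natural sequence $\cdots\to K^2\to K^1\to K^0=\Si_+P$ with
\[
K^m/K^{m+1}\simeq\Si_+B\wedge D_mH,\qquad K^m\in\V_{mc}.
\]
For $B=*$, the $K^m$ preserve sifted colimits in $H$, and $K^1\to K^1/K^2$ is the counit $\Si\Oi H\to H$. The same holds when $H$ and $B$ are Weiss functors.
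\end{proposition}

\subsection{Finite \'etale and framed transfers}

The first lemma is a form of a splitting due to Bachmann \cite{Ba3}. For a pointed presheaf $Z$, put $C(Z)=Z\odot\mathbb{F}(*)$. Let $\iota\colon\Si Z\to\Si_+Z\to\Si_+C(Z)$ be the natural map, where $\Si Z$ is viewed as the fiber of $\Si_+Z\to\one$.

\begin{lemma}\label{lem:free}
The maps $\mu_m\circ D_m\iota$ induce an equivalence $\bigvee_{m\geq 0}D_m\Si Z\simeq\Si_+C(Z)$.
\end{lemma}

\begin{proof}
Both sides preserve sifted colimits, so we may take $Z=U_+$. The target is then $\bigvee_mD_m\Si_+U$. By the binomial formula, the map is triangular with identities on the diagonal.
\end{proof}

\begin{lemma}\label{lem:assembly}
For $N\in\mathcal{P}^{\op{fr}}$ and a pointed presheaf $Z$, the natural map $Z\odot N\to Z\odot^{\op{fr}}N$ becomes an equivalence after applying $\Si_+$.
\end{lemma}

\begin{proof}
By sifted colimits, we may assume that $Z=U_+$ and that $N$ is represented by a smooth scheme $U'$. A section of $N$ over $S$ is then a framed finite syntomic $S$-scheme $\Gamma$ with a map to $U'$. Both sides map to $N$. Since colimits of presheaves are universal, it suffices to compare their pullbacks along such a section. The pullback of the right side is the Weil restriction $\op{Res}_{\Gamma/S}U$.

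By the bar resolution, the left side is $|\mathbb{F}(U\times\mathbb{F}^\bullet N)|$. An $i$-simplex of its pullback is a chain
\[
\Gamma\to\Gamma_i\to\cdots\to\Gamma_0\to U
\]
with all $\Gamma_l$ finite \'etale over $S$. The realization is thus the classifying space of the category of diagrams $\Gamma\to\Gamma_0\to U$. We may require $\Gamma\to\Gamma_0$ to be surjective, because passing to the image is an adjoint to the inclusion of this subcategory.

With this restriction, the chains $\Gamma\to\Gamma_i\to\cdots\to\Gamma_0$ are classified by an \'etale $S$-scheme. Indeed, ordered decompositions of $\Gamma$ into nonempty open and closed parts are classified by an \'etale scheme of idempotents, on which the symmetric group acts freely, and refinement is an open and closed condition. Adding the map $\Gamma_0\to U$, we obtain a simplicial smooth $S$-scheme $J_\bullet$ whose formation commutes with arbitrary base change.

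It remains to show that $|J_\bullet|\to\op{Res}_{\Gamma/S}U$ is an equivalence in $\SH(S)$. By (C), we may replace $S$ by the spectrum of a field of characteristic $0$. Then $\Gamma$ retracts onto $\Gamma_{\op{red}}$, which is its finest \'etale quotient, also after base change. So $|J_\bullet|\simeq\op{Res}_{\Gamma_{\op{red}}/S}U$, and our map is a section of the restriction $\op{Res}_{\Gamma/S}U\to\op{Res}_{\Gamma_{\op{red}}/S}U$. Since $U$ is smooth, this restriction is a composite of affine bundles.
\end{proof}

\subsection{Construction of the filtration}

\begin{proof}[Proof of Proposition~\ref{prop:filt}]
We use Weiss functors of an auxiliary bundle $W$, of any rank $w\geq 0$. For $N\in\mathcal{P}^{\op{fet}}$, put $A(W)=\Si_+(S^W\odot N)$ and $\bar A=\op{fib}(A\to\one)$. We claim that
\begin{enumerate}[(i)]
\item $R_mA$ has values in $\V_{mw}$, and $R_1A=\bar A$;
\item the maps $D_mT_1\bar A\leftarrow D_m\bar A\xrightarrow{\mu_m}A$ become equivalences after applying $L_m$.
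\end{enumerate}
Both claims are stable under sifted colimits in $N$, so we may take $N=\mathbb{F}(U)$. Then $A\simeq\bigvee_jD_j(S^W\wedge\Si_+U)$ by Lemma~\ref{lem:free}. The $j$-th summand lies in $\M_j$ and has values in $\V_{jw}$. The claims follow from Lemma~\ref{lem:mono} and the binomial formula.

Now take $N=\Oi H$ with $H\in\V_0$. By Lemma~\ref{lem:assembly} and the recognition principle,
\[
A(W)\simeq\Si_+\Oi(H\wedge S^W),
\]
compatibly with the $\mu_m$. The counit induces $T_1\bar A\simeq H\wedge S^W$. To see this, reduce by sifted colimits to $H=\Si_+U$. The unit then provides a section of the counit, and this section is a $T_1$-equivalence by Theorem~\ref{thm:abh}(1) and Lemma~\ref{lem:agree}. If $H\in\V_c$, then (i), applied to $\T^{-c}\wedge H$ and $W\oplus k^c$, shows that $R_mA(0)\in\V_{mc}$.

The space $P$ is a torsor over $B$ under $\Oi H$. Hence $\Si_+P$ is a module over $A(0)$ with $\Si_+P\wedge_{A(0)}\one\simeq\Si_+B$. Put
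\[
K(W)=\Si_+P\wedge_{A(0)}A(W),\qquad K^m=R_mK(0).
\]
The bar construction shows that $K^m\in\V_{mc}$. The projection to $B$ and the counit give the left map below, and the action of $A$ gives the right map:
\[
\Si_+B\wedge D_m(H\wedge S^W)\longleftarrow K\wedge D_m\bar A\longrightarrow K.
\]
Both are $L_m$-equivalences. By the bar construction, it suffices to check this when $\Si_+P$ is replaced by a free $A(0)$-module. In that case it follows from (ii), since $T_m(\bar A\wedge D_m\bar A)=0$ by Lemma~\ref{lem:agree}. Evaluation at $W=0$ identifies $K^m/K^{m+1}$.

All objects and maps used here are defined naturally over any smooth base. The statement for Weiss functors follows, as equivalences can be tested on values.
\end{proof}

The linearization $\Phi_m=\op{colim}_i\Sigma^{-i}D_m\Sigma^i$, $m\geq 1$, is exact and preserves colimits. It sends $\M_j$ to $\M_{mj}$, and $\Phi_1=\op{id}$.

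\begin{corollary}\label{cor:linear}
Let $H\in\V_c$ with $c\geq 1$. Then $\Phi_mH\in\V_{mc}$, and $\sigma\omega H$ has a natural decreasing filtration whose $m$-th stage lies in $\V_{mc}$ and whose $m$-th quotient is $\Phi_mH$, for $m\geq 1$. The first quotient map is the counit. The same holds for Weiss functors.
\end{corollary}

\begin{proof}
We have $\sigma\omega H=\op{colim}_i\Sigma^{-i}\Si\Oi\Sigma^iH$, so we can linearize the filtration of Proposition~\ref{prop:filt} for $B=*$. For the estimates, let $G\colon\V_c\to\V_{mc}$ be a reduced functor preserving sifted colimits. Then $G(\Sigma H)=|G(H^{\vee\bullet})|$ has no $0$-simplices, so it lies in $\Sigma\V_{mc}$. Thus $\Sigma^{-1}G\Sigma$ has the same properties as $G$, and we can iterate.
\end{proof}

\section{The Taylor tower of a Stiefel bundle}\label{sec:tower}

\subsection{Geometric setup}

Fix $l\geq 1$. Let $F_l(V)$ be the motivic space of subbundle inclusions $\mathscr{O}^l\to V$, so that $F_1(V)=V\setminus 0$. We consider it as an unpointed Weiss functor on the bundles with
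\[
s:=\op{rk}V-l-1\geq 1.
\]

\begin{lemma}\label{lem:stiefel}
The values of $F_l$ lie in $O(S^{4,2})$. The fiber of $\Si_+F_l\to\one$ is a finite iterated extension of functors each of which, for some $n\geq 1$, lies in $\M_n$ and has values in $\V_{ns+1}$.
\end{lemma}

\begin{proof}
The first claim follows from Theorem~\ref{thm:abh}(2) and the standard fiber sequences $\A^{r-i}\setminus 0\to F_{i+1}(k^r)\to F_i(k^r)$, cf.~\cite[Chapter 8]{Mo}.

The cofiber of $\Si_+F_{i+1}(V)\to\Si_+F_i(V)$ is the Thom spectrum of $V/\mathscr{O}^i$ over $F_i(V)$. Scaling the extension class deforms $V$ to $V/\mathscr{O}^i\oplus\mathscr{O}^i$ over $\A^1$, naturally in $V$. So this cofiber is $\Si_+F_i(V)\wedge S^V\wedge\T^{-i}$. Hence $\Si_+F_l$ is an iterated extension of smash products of the functors $\Sigma^{-1}S^V\wedge\T^{-i}$ with $0\leq i<l$. These lie in $\M_1$ and have values in $\V_{s+1}$.
\end{proof}

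\subsection{Definition of the layers}

\begin{proposition}\label{prop:tower}
Let $F=F_l$. Then $T_0F=*$. For $n\geq 1$ there are functors $H_n^l\in\M_n$ with values in $\V_{ns+1}$ and fiber sequences
\[
T_nF\to T_{n-1}F\to\Oi\Sigma H_n^l.
\]
The map $F\to T_nF$ is $((n+1)s+1)$-connective. For $H_n:=H_n^1$, we have $\Sigma H_1(V)=S^V$ and $\Sigma H_2=D_2H_1$.
\end{proposition}

\begin{proof}
We drop the index $l$. We construct maps $F\to P_n$ inductively, starting from $P_0=*$, such that the cofiber $C_n$ of $\Si_+F\to\Si_+P_n$ satisfies $T_nC_n=0$. For $n=0$ this holds by Lemma~\ref{lem:stiefel}. Given $P_{n-1}$, set
\[
\Sigma H_n=T_nC_{n-1},\qquad P_n=\op{fib}(P_{n-1}\to\Oi C_{n-1}\to\Oi\Sigma H_n).
\]
The map $F\to P_{n-1}$ lifts canonically to $P_n$.

Suppose that $H_i$ lies in $\M_i$ and has values in $\V_{is+1}$ for all $i\leq t$. Apply Proposition~\ref{prop:filt} repeatedly. For any $M$, we obtain a finite filtration of $\Si_+P_t$ whose quotients are the functors
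\begin{equation}\label{eq:pieces}
D_{m_1}H_1\wedge\cdots\wedge D_{m_t}H_t,\qquad 0\leq m_i<M,
\end{equation}
together with remainder terms having values in $\V_{Ms}$. For large $M$, the remainders are killed by any given $T_n$, by Lemma~\ref{lem:agree}. The functor \eqref{eq:pieces} lies in $\M_e$, where $e=\sum im_i$. If $e>t$, then $\sum m_i\geq 2$, so it has values in $\V_{es+2}$.

Take $t=n-1$. In the cofiber sequence
\begin{equation}\label{eq:Hn}
L_n\Si_+F\to L_n\Si_+P_{n-1}\to\Sigma H_n,
\end{equation}
the first two terms lie in $\M_n$, with values in $\V_{ns+1}$ and $\V_{ns+2}$, respectively. So $H_n$ lies in $\M_n$ and has values in $\V_{ns+1}$.

Next we show that $T_nC_n=0$. Let $C'$ be the cofiber of $\Si_+P_n\to\Si_+P_{n-1}$, so that $C_n\to C_{n-1}\to C'$ is a cofiber sequence. The $T_n$-equivalence $C_{n-1}\to\Sigma H_n$ factors through a map $\kappa\colon C'\to\Sigma H_n$. It suffices to show that $\kappa$ is a $T_n$-equivalence. Evaluate at $k^r$ and choose a base point of $F(k^r)$. Since $P_{n-1}$ is $(s+1)$-connective, (A) shows that $\Sigma\Si\Oi H_n\to C'$ has $((n+1)s+3)$-connective cofiber. Its composite with $\kappa$ is the suspended counit, whose fiber lies in $\V_{2ns+2}$ by Proposition~\ref{prop:filt}. Thus $\kappa$ is $(n+1)s$-connective, and Lemma~\ref{lem:agree} applies. This completes the induction.

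Now $C_n$ is the cofiber of $R_{n+1}\Si_+F\to R_{n+1}\Si_+P_n$. By Lemma~\ref{lem:stiefel} and \eqref{eq:pieces} with $t=n$, it is $((n+1)s+2)$-connective. The values of $P_n$ lie in $O(S^{4,2})$ by Theorem~\ref{thm:abh}(2). So $F\to P_n$ is $((n+1)s+1)$-connective by Lemma~\ref{lem:detect}. Lemmas~\ref{lem:agree} and \ref{lem:mono} give $T_nF\simeq T_nP_n\simeq P_n$.

For $l=1$ we have $C_0=S^V$, and \eqref{eq:Hn} gives $\Sigma H_2=D_2H_1$.
\end{proof}

\section{The layers: statement of the theorem}\label{sec:statement}

\subsection{The topological input}

The following summarizes results of Goodwillie \cite{Go}, Johnson \cite{Jo} and Arone--Mahowald \cite[Sections 3 and 4]{AM}.

\begin{theorem}\label{thm:top}
The identity functor of pointed spaces has a tower of approximations $G_j$ which commute with filtered colimits and satisfy the following.
\begin{enumerate}[(1)]
\item If $Z$ is $s$-connected, $s\geq 1$, then $Z\to G_jZ$ is $((j+1)s+1)$-connective.
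\item The fiber of $G_jZ\to G_{j-1}Z$ is the infinite loop space of $\mathbb{D}_jZ=(\partial_j\wedge Z^{\wedge j})_{h\Sigma_j}$. The spectrum $\partial_j$ is a finite wedge of spheres of dimension $1-j$.
\item Let $m$ be odd and $p$ a prime. Then $(\mathbb{D}_jS^m)_{(p)}=0$ unless $j=p^a$ with $a\geq 0$. In that case its lowest nonzero homology is in degree $j(m+1)-2a-1$.
\item For even $m$, we have $(\mathbb{D}_jS^m)_{(p)}=0$ unless $j=p^a$ or $j=2p^a$.
\end{enumerate}
\end{theorem}

\subsection{Statement of results}

Fix a prime $p$. For odd $p$, write $H_{(p)}=H^+\vee H^-$, where $\langle-1\rangle$ acts as $\pm 1$ on $H^\pm$. For $p=2$, put $H^+=H_{(2)}$ and $H^-=0$. If $k$ is not formally real, then $H^-=0$ for all $p$, since $\op{W}(k)[1/2]=0$.

\begin{theorem}\label{thm:layers}
Let $r\geq 3$ and $l\geq 1$.
\begin{enumerate}[(1)]
\item The spectrum $H_n(k^r)$ has the filtration described in Theorem~\ref{thm:main}(1).
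\item The spectrum $H_n^l(k^{r+l-1})^+$ vanishes unless $n=p^a$ with $a\geq 0$. In that case it is $(nr-2a-1)$-connective.
\item The spectrum $H_n^l(k^{r+l-1})^-$ vanishes unless $n=p^a$ or $n=2p^a$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:proof}. We first deduce two statements from the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:range}]
The tower is that of Proposition~\ref{prop:tower}. An integer $n\geq 3$ has the form $p^a$ or $2p^a$ for at most one prime $p$. A spectrum whose localizations at all other primes vanish is $p$-primary torsion. So Theorem~\ref{thm:main} follows from Theorem~\ref{thm:layers}.

After a choice of base point, $T_1F_1(k^r)=\Oi\Si(\A^r\setminus 0)$. If $k$ is not formally real, all higher layers are $p$-locally $(pr-3)$-connective. Only finitely many layers contribute to a given homotopy sheaf, and the corollary follows.
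\end{proof}

\section{The layers: proof of the theorem}\label{sec:proof}

\subsection{Exactness of layers}

For a Weiss functor $G$ with values in pointed spaces, put $\mathbb{L}_nG=T_n\Si L_nG$. In this section, $s\geq 1$ denotes $\op{rk}V$ minus a constant.

\begin{lemma}\label{lem:exact}
Let $n\geq 1$.
\begin{enumerate}[(1)]
\item If $L_nG\simeq\Oi H$, where $H\in\M_n$ has values in $\V_{ns+1}$, then $\mathbb{L}_nG\simeq H$.
\item Let $G'\to G\to G''$ be a fiber sequence such that $L_nG'$ and $L_nG''$ are $(ns+1)$-connective. Then so is $L_nG$, and $\mathbb{L}_nG'\to\mathbb{L}_nG\to\mathbb{L}_nG''$ is a cofiber sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
The fiber of the counit in (1) is $2ns$-connective by Proposition~\ref{prop:filt}. In (2), the functor $L_n$ preserves the fiber sequence. By (A), the suspension spectra form a cofiber sequence up to a $2ns$-connective error. Both errors are killed by $T_n$, by Lemma~\ref{lem:agree}.
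\end{proof}

\subsection{From $S^1$-spectra to $\mathbb{P}^1$-spectra}

\begin{proposition}\label{prop:linear}
Let $E$ be a Weiss functor with values in $\bigcup_i\mathcal{O}_i$. Suppose that $\sigma E$ lies in $\M_j$, $j\geq 1$, and has values in $\V_{js+1}$. Then $L_nE\simeq\omega H_n'$, where $H_n'\in\M_n$ has values in $\V_{ns+1}$. Moreover, $H_n'$ has a finite filtration with one quotient $\Sigma^{-b}\Phi_{m_1}\cdots\Phi_{m_b}\sigma E$ for each ordered factorization $n=m_1\cdots m_b\,j$ with all $m_i\geq 2$.
\end{proposition}

\begin{proof}
We use the linear version of the construction in Proposition~\ref{prop:tower}. Put $E_{\leq 0}=0$. Suppose given $E\to E_{\leq n-1}$ such that $C_{n-1}=\sigma(E_{\leq n-1}/E)$ is killed by $T_{n-1}$. Set
\[
\Sigma H_n'=T_nC_{n-1},\qquad E_{\leq n}=\op{fib}(E_{\leq n-1}\to\omega\Sigma H_n').
\]
The functor $\sigma E_{\leq n-1}$ is an iterated extension of the $\sigma\omega H_i'$ with $i<n$. By induction and Corollary~\ref{cor:linear}, it is filtered with quotients $\Phi_mH_i'\in\M_{mi}$, up to remainders of arbitrarily high order. Hence $L_n\sigma E_{\leq n-1}$ has a finite filtration with quotients $\Phi_mH'_{n/m}$, for the divisors $m\geq 2$ of $n$. These have values in $\V_{ns+2}$. Consider the cofiber sequence
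\[
L_n\sigma E\to L_n\sigma E_{\leq n-1}\to\Sigma H_n'.
\]
Its first term is $\sigma E$ for $n=j$ and zero otherwise. Since the $\Phi_m$ are exact, the assertions about $H_n'$ follow by induction.

The functor $C_n$ is the fiber of $C_{n-1}\to\Sigma\sigma\omega H_n'$. The counit $\sigma\omega H_n'\to H_n'$ is a $T_n$-equivalence by Corollary~\ref{cor:linear}, so $T_nC_n=0$. It follows that $C_n$ is the cofiber of $R_{n+1}\sigma E\to R_{n+1}\sigma E_{\leq n}$, which is $(n+1)s$-connective. By Lemma~\ref{lem:detect}(1), so is $E_{\leq n}/E$. Therefore $T_nE\simeq T_nE_{\leq n}\simeq E_{\leq n}$.
\end{proof}

\subsection{From spaces to $S^1$-spectra}

\begin{proof}[Proof of Theorem~\ref{thm:layers}(1)]
Consider the Weiss functor $Z(V)=F_1(V\oplus k)$, pointed by $(0,1)$. Put $r=\op{rk}V+1$ and $s=r-2$, so that $Z$ is $s$-connected. Proposition~\ref{prop:tower} and Lemma~\ref{lem:exact}(1) give $\mathbb{L}_nZ(V)\simeq H_n(V\oplus k)$.

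Apply the functors $G_j$ of Theorem~\ref{thm:top} to the sections of $Z$, and then apply $\Lmot$. Since the $G_j$ commute with stalks, Morel's results in Section~\ref{sec:prelims} give fiber sequences of Weiss functors
\[
\Omega^\infty_{S^1}E_j\to\Lmot G_jZ\to\Lmot G_{j-1}Z,\qquad E_j=(\partial_j\wedge\Sigma^\infty_{S^1}Z^{\wedge j})_{h\Sigma_j}.
\]
They also show that $Z\to\Lmot G_nZ$ is $((n+1)s+1)$-connective. By Lemma~\ref{lem:agree}, this map is an $L_n$-equivalence.

The functor $\Si Z$ lies in $\M_1$ and has values in $\V_{s+1}$. Since $\partial_j$ is a wedge of $(1-j)$-spheres, $\sigma E_j$ lies in $\M_j$ and has values in $\V_{js+1}$. So Proposition~\ref{prop:linear} applies to $E_j$. By Lemma~\ref{lem:exact}, $\mathbb{L}_nZ$ is an iterated extension of the resulting functors $H_n'$, for $1\leq j\leq n$. This is the claimed filtration.
\end{proof}

\subsection{Vanishing of the quotients}

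We keep the prime $p$ fixed. Let $Y=\Sigma^{-1}\T^r$ and $Y_j=(\partial_j\wedge Y^{\wedge j})_{h\Sigma_j}$.

\begin{lemma}\label{lem:Yj}
We have $Y_j^+=0$ unless $j=p^a$, in which case $Y_j^+\in\Sigma^{-2a-1}\V_{jr}$. We have $Y_j^-=0$ unless $j=p^a$ or $j=2p^a$.
\end{lemma}

\begin{proof}
Let $\Lambda=\op{H}_{1-j}(\partial_j)$. There is a first quadrant spectral sequence of homotopy modules
\[
\op{H}_t\big(\Sigma_j;\Lambda\otimes\bm\pi_u(Y^{\wedge j})\big)\Rightarrow\bm\pi_{t+u+1-j}(Y_j),
\]
where $u\geq j(r-1)$ and group homology is computed on stalks. A transposition acts on $Y^{\wedge j}$ by $-\langle-1\rangle^r$. Filter $\bm\pi_u$ by the submodule on which $\langle-1\rangle^r$ acts as $1$. Then $\Sigma_j$ acts by the sign character on the submodule, and trivially on the quotient. For odd $p$, the plus part involves only the sign character.

On the other hand,
\[
\op{H}_t(\Sigma_j;\Lambda\otimes\op{sgn}^m)=\op{H}_{t+1-j+jm}(\mathbb{D}_jS^m).
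\]
By Theorem~\ref{thm:top}(3), the homology for the sign character vanishes $p$-locally unless $j=p^a$ and $t+1-j\geq j-2a-1$. For $p=2$ the same holds for the trivial character, because the groups are finitely generated and the two characters agree modulo $2$. By universal coefficients, the vanishing persists after tensoring the coefficients with any $\mathbb{Z}_{(p)}$-module.

Thus $Y_j^+=0$ unless $j=p^a$, and then $Y_j^+$ is $(jr-2a-1)$-connective. It is also $jr$-effective, which proves the first claim. The second claim follows in the same way, using also Theorem~\ref{thm:top}(4).
\end{proof}

\begin{lemma}\label{lem:Phi}
Let $m\geq 2$ and $H\in\SH(k)$.
\begin{enumerate}[(1)]
\item We have $(\Phi_mH)^+=0$ unless $m$ is a power of $p$.
\item We have $(\Phi_mH)^-=0$ unless $m=2$.
\item We have $(\Phi_mH)_{(p)}\simeq\Phi_m(H^+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Dm}, $\Phi_mH$ is a colimit of spectra $g_\sharp\phi_q(H)$, where
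\[
\phi_q(H)=\op{colim}_i\Sigma^{-i}q_\otimes(\Sigma^iq^*g^*H).
\]
The formation of $\phi_q$ commutes with base change. By (C), it suffices to prove the vanishing statements for $\phi_{L}(H)\in\SH(K)$, where $K/k$ is a field extension and $L$ is an \'etale $K$-algebra of degree $m$.

If $L$ is not a field, then $\phi_L(H)=0$. Indeed, the norm is then a smash product of two reduced functors. The transition maps of the colimit therefore factor through the diagonal $S^1\to S^1\wedge S^1$, which is null.

We use two detection principles. First, plus parts are detected over any extension $K'/K$ of degree prime to $p$. For restriction followed by transfer is multiplication by the trace form \cite{Ho1}, and a form of rank prime to $p$ is a unit in $\op{GW}(K)^+$. (This ring is local for $p=2$, and equals $\mathbb{Z}_{(p)}$ for odd $p$.) Second, minus parts are detected over the real closures of $K$, by Bachmann's theorem \cite{Ba2}.

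(1) Let $K'$ be the fixed field of a Sylow $p$-subgroup of the Galois group of a splitting field of $L$. If $m$ is not a power of $p$, this subgroup cannot act transitively on the $m$ geometric points of $L$. So $L\otimes_KK'$ is not a field.

(2) A real closed field has no field extension of degree $\geq 3$.

(3) As $\Phi_m$ preserves colimits, we have to show that $\phi_L(H^-)=0$ for odd $p$. By the two principles, we may assume that $K$ contains $\sqrt{-1}$ or is real closed. If $L$ is a field, then in both cases it contains $\sqrt{-1}$. So the pullback of $H^-$ to $L$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layers}(2) and (3)]
First let $l=1$, and consider a quotient $\Sigma^{-b}\Phi_{m_1}\cdots\Phi_{m_b}Y_j$ of the filtration. Suppose that its plus part is nonzero. By Lemmas~\ref{lem:Yj} and \ref{lem:Phi}, we have $j=p^{a'}$ and all $m_i$ are powers of $p$. Hence $n=p^a$ with $a'+b\leq a$. The functor $\Phi_m$ is exact and sends $\V_c$ to $\V_{mc}$. So the plus part lies in $\Sigma^{-b-2a'-1}\V_{nr}$, and it is $(nr-2a-1)$-connective.

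Suppose that the minus part is nonzero. If $b=0$, then $n=j$ has the form $p^a$ or $2p^a$. If $b>0$, then $m_1=2$ and $(\Phi_{m_2}\cdots\Phi_{m_b}Y_j)^+\neq 0$, so $n=2p^a$.

For general $l$, apply Lemma~\ref{lem:exact} to the fiber sequence of pointed Weiss functors
\[
F_1(V\oplus k)\to F_l(V\oplus k^l)\to F_{l-1}(V\oplus k^l).
\]
By induction, $H_n^l(k^{r+l-1})$ is an iterated extension of the spectra $H_n(k^i)$ with $r\leq i\leq r+l-1$. The result follows from the case $l=1$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $k\subset\mathbb{C}$. Complex realization takes $D_m$ to the topological extended power, so it kills $\Phi_m$ for $m\geq 2$. The realization of $H_n(k^r)$ is therefore $\mathbb{D}_nS^{2r-1}$. For $n=p^a$, this has nonzero homology in degree $2nr-2a-1$. Since $H_n(k^r)$ is $nr$-effective, it cannot be $(nr-2a)$-connective. So every prime power occurs, and the bound in Theorem~\ref{thm:main}(3) is optimal.
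\end{remark}

\section{Euler classes for modules of arbitrary corank}\label{sec:euler}

Let $X$ be a smooth affine $k$-scheme of dimension $d$. Let $\E$ be a vector bundle of rank $r+l-1$ on $X$, where $r\geq 3$ and $l\geq 1$.

\begin{definition}
Given a section of $T_{n-1}F_l(\E)$ over $X$, the \emph{$n$-th Euler class}
\[
\op{e}_n(\E)\in[\one_X,\Sigma H_n^l(\E)]
\]
is its image under the map $T_{n-1}F_l(\E)\to\Oi\Sigma H_n^l(\E)$ of Proposition~\ref{prop:tower}.
\end{definition}

A lift of the section to $T_nF_l(\E)$ is the same as a nullhomotopy of $\op{e}_n(\E)$. For $l=1$, the class $\op{e}_1(\E)$ is the zero section $\one_X\to S^{\E}$. This is the stable cohomotopy Euler class, which lifts the Chow--Witt Euler class.

\begin{theorem}\label{thm:general}
The bundle $\E$ has a free summand of rank $l$ if and only if the successive lifts can be chosen so that $\op{e}_n(\E)=0$ for all $n\leq(d-2)/(r-2)$. For larger $n$, the group $[\one_X,\Sigma H_n^l(\E)]$ vanishes. Moreover:
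\begin{enumerate}[(1)]
\item For $n\geq 3$, this group vanishes unless $n=p^a$ or $n=2p^a$, and then it is $p$-primary torsion.
\item If $k$ is not formally real and $n\geq 2$, it vanishes unless $n=p^a$ and $p^ar-2a\leq d$, and then it is $p$-primary torsion.
\end{enumerate}
\end{theorem}

\begin{proof}
A free summand gives a section of $F_l(\E)$, hence compatible sections of all $T_nF_l(\E)$.

Conversely, put $N=\lfloor(d-2)/(r-2)\rfloor$, or $N=0$ if $d<2$. Since $s=r-2$, the map $F_l\to T_NF_l$ is $d$-connective. By (B), every section of $T_NF_l(\E)$ lifts to $F_l(\E)$. The scheme of inclusions $\mathscr{O}^l\to\E$ with a chosen complement is an affine bundle over the scheme of inclusions. Hence $F_l(\E)$ maps to the motivic space over $X$ of lifts of the classifying map along
\[
\Lmot{\op{B}}\op{GL}_{r-1}\to\Lmot{\op{B}}\op{GL}_{r+l-1}.
\]
So the classifying map lifts. Affine representability \cite[Theorem 1]{AHW} identifies homotopy classes of maps $X\to\Lmot{\op{B}}\op{GL}_i$ with isomorphism classes of rank $i$ bundles, and we get $\E\cong\E'\oplus\mathscr{O}^l$.

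Zariski locally, $H_n^l(\E)$ is pulled back from $H_n^l(k^{r+l-1})$. The statements about the groups therefore follow from (B), Proposition~\ref{prop:tower} and Theorem~\ref{thm:layers}, using that $\one_X$ is compact.
\end{proof}

Theorem~\ref{thm:split} is the case $l=1$, combined with the last statement of Proposition~\ref{prop:tower}.

\begin{example}
In the first dimension where $\op{e}_2$ occurs, it can be expressed by Milnor--Witt K-cohomology. Let $l=1$ and $d=2r-2$. For a double cover $q$, the spectrum $\Sigma^{-1}q_\otimes S^1$ is the cofiber of $q_\sharp\one\to\one$. This gives a cofiber sequence
\[
\Sigma^{-2}S^{\E\oplus\E}\to D_2(\Sigma^{-1}S^{\E})\to\Sigma^{-1}D_2S^{\E},
\]
whose last term is $(d+1)$-connective. So the group containing $\op{e}_2(\E)$ is a quotient of $\op{H}^d(X,\mathbf{K}^{\op{MW}}_{d+2})$. The first map is invariant under the transposition, so this quotient is killed by $1+\langle-1\rangle^r$. For odd $r$ it is thus a quotient of $\op{H}^d(X,\mathbf{I}^{d+2})$, and for even $r$ it is killed by $2$.
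\end{example}

In topology, Arone and Dwyer \cite{AD} identify $\mathbb{D}_{p^a}S^{2r-1}$, up to a shift, with the Steinberg summand of a Thom spectrum over ${\op{B}}(\mathbb{Z}/p\mathbb{Z})^a$. A motivic version of this would make the groups in Theorem~\ref{thm:general} more accessible to computation.

\begin{question}
Let $k$ be algebraically closed. Is $\Sigma^aH_{p^a}(k^r)$ the $p$-local Steinberg summand of the motivic homotopy orbits of $Y^{\wedge p^a}$ over the \'etale classifying space of $(\mathbb{Z}/p\mathbb{Z})^a$?
\end{question}

\end{document}
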